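# Two-convex ancient mean curvature flows without noncollapsing, convexity or entropy bounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Angenent, Daskalopoulos and Šešum classified the closed ancient mean curvature flows that are uniformly two-convex and noncollapsed. We show that for $n\ge3$ uniform two-convexity alone suffices: every closed, immersed, uniformly two-convex ancient solution in $\mathbb R^{n+1}$ is a shrinking sphere or the ancient oval. More generally, for all $n\geq 2$, every complete immersed ancient solution with $H>0$ and $|A|\le\Lambda H$ has $A\ge0$. Both results follow from a convexity estimate whose constants depend only on the dimension and the pinching. The main new tool is a lemma on short loops, which shows that a pinched immersed flow is locally embedded at a definite parabolic scale.

## 1. Introduction

Let $M^n$, $n\ge2$, be a connected manifold without boundary and let $I$ be an open interval. A *flow* is a smooth family of immersions $F:M\times I\to\mathbb R^{n+1}$ with $\partial_tF=-H\nu$. We write $g_t$ for the induced metric, $d\mu$ for its measure, $A$ for the second fundamental form, and $\lambda_1\le\dots\le\lambda_n$ for the principal curvatures. The flow is *ancient* if $I=(-\infty,T)$.

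We call a flow *complete* if it belongs to one of the two usual classes:

* **(P)** $F$ is proper on $M\times J$ for every compact interval $J\subset I$;
* **(B)** every $g_t$ is complete, and $|A|$ is bounded on $M\times J$ for every compact interval $J\subset I$.

Flows of closed manifolds belong to both classes. A flow is *pinched* if $H>0$ and $|A|\le\Lambda H$ for a constant $\Lambda$. It is *uniformly $k$-convex* if $H>0$ and $\lambda_1+\dots+\lambda_k\ge\beta H$ for a constant $\beta>0$.

If $k\le n-1$, uniform $k$-convexity gives $\lambda_k>0$, and hence uniform $(n-1)$-convexity. Then $\lambda_n\le H$ and $\lambda_1\ge-(n-2)H$, so the flow is pinched.

### Previous results

Angenent, Daskalopoulos and Šešum [ADS] proved that a closed, noncollapsed, uniformly two-convex ancient flow is either a shrinking sphere or the $O(1)\times O(n)$-invariant oval of White [Wh] and Haslhofer–Hershkovits [HH]. Brendle and Choi [BC] treated the noncompact case. Noncollapsing has since been replaced by several other hypotheses.

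1. *Convexity.* For $n\ge3$, Bourni, Langford and Lynch [BLL] replaced it by the assumption that the time slices bound convex bodies.
2. *A multiplicity-one cylindrical tangent flow at $-\infty$.* Such flows were classified for $\mathbb R\times S^{n-1}$ in [CHH, CHHW], and for all cylinders by Bamler and Lai [BL]. See also [CDZ] for ovals.
3. *Pinching together with an area bound.* Langford [L1] proved convexity of closed pinched ancient flows with "bounded rescaled volume". Lee, Naff and Zhu [LNZ, Theorem 1.3] proved $A\ge0$ for pinched ancient flows with finite entropy and polynomial curvature growth. Cheng [C, Theorem 1.3] proved it in class (P), assuming a Euclidean area growth bound that is uniform in time.
4. *Strong quadratic pinching.* Ruatta [R] proved convexity and a classification in class (P), in any codimension and with no area bound, assuming $|A|^2\le(\frac4{3n}-\varepsilon)H^2$. Uniform two-convexity does not imply this condition pointwise in any dimension. The condition admits $\mathbb R^k\times S^{n-k}$ only when $4k<n$.

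### New results

None of the following results assumes embeddedness, convexity, noncollapsing, or any bound on area or entropy.

**Theorem 1.** *Let $n\ge3$, and let $F$ be a complete, uniformly two-convex ancient flow. Then every $F(\cdot,t)$ is an embedding. Up to rigid motions, time translation and parabolic scaling, the flow is*

* *the shrinking sphere or the White–Haslhofer–Hershkovits oval, if $M$ is compact;*
* *the shrinking cylinder $\mathbb R\times S^{n-1}$ or the bowl soliton, if $M$ is noncompact.*

Thus for $n\geq3$ the noncollapsing hypothesis of [ADS] can simply be deleted. We prove this by reducing to the known classification, by means of the next theorem. That theorem removes the area hypotheses in item 3.

**Theorem 2.** *Let $n\ge2$. Every complete pinched ancient flow satisfies $A\ge0$.*

Theorem 2 comes from an a priori estimate for flows that need not be ancient. Let $\mathrm{Sym}$ be the space of symmetric $n\times n$ matrices, on which $O(n)$ acts by conjugation. Call a matrix *cylindrical* if it equals $\frac1j\Pi$, where $\Pi$ is an orthogonal projection of rank $j\in\{1,\dots,n\}$.

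**Theorem 3.** *Let $K\subset\mathrm{Sym}$ be a compact $O(n)$-invariant set of matrices of trace one. Let $\psi:\mathrm{Sym}\to\mathbb R$ be convex and $O(n)$-invariant, with $\psi\le0$ at every cylindrical matrix in $K$. For every $\varepsilon>0$ there is a constant $\Theta=\Theta(n,K,\psi,\varepsilon)$ such that every complete flow on an interval $(0,T)$ with $H>0$ and $A/H\in K$ satisfies*
$$\psi(A/H)\le\varepsilon\qquad\text{wherever } tH^2\ge\Theta .$$

Taking $K=\{\operatorname{tr}B=1,\ |B|\le\Lambda\}$ and $\psi=-\lambda_1$ gives, for pinched flows,
$$\lambda_1\ge-\varepsilon H-C(n,\Lambda,\varepsilon)\,t^{-1/2}.\tag{1.1}$$
For uniformly $k$-convex flows with $k\le n-1$, taking $\psi=\lambda_n-\frac1{n-k+1}$ gives
$$\lambda_n\le\Big(\frac1{n-k+1}+\varepsilon\Big)H+C(n,\beta,\varepsilon)\,t^{-1/2}.$$
These are versions of the Huisken–Sinestrari convexity and cylindrical estimates [HS1, HS2] with universal constants. In [HS1, HS2], and in the local versions [L2, C], the constants also depend on an area or a curvature integral.

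**Corollary 4.** *Let $n\ge2$, and let $F$ be a complete ancient flow. Assume either that*

*(a) $F$ is uniformly $(n-1)$-convex, or that*

*(b) $M$ is compact, $F$ is pinched, and the flow is not contained in a slab.*

*Then the flow is embedded, convex and noncollapsed. Consequently, by [BL], it is a shrinking sphere, an ancient oval, a bowl soliton or a flying wing, possibly times a Euclidean factor. In case (b) with $n=2$, it is the sphere or the White–Haslhofer–Hershkovits oval.*

**Sharpness.** The ancient pancakes of [Wa, BLT] show that Theorem 1 fails for $n=2$. They also show that it fails for every $n$ if $\beta=0$ is allowed. Mramor and Payne [MP] constructed nonconvex ancient flows with $H>0$, so pinching is needed in Theorem 2. The product of a self-intersecting Abresch–Langer curve [AL] with $\mathbb R^{n-1}$ shows that the flows in Theorem 2 need not be embedded.

### Method

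Section 2 proves the loop lemma. It gives a bound for $\iint H\,d\mu\,dt$ on intrinsic regions whose squared radius is a small multiple of the distance in time to the ends of $I$.

Sections 3 and 4 use this bound in integral estimates. The underlying Poincaré inequality, derived from Simons' identity, goes back to Huisken [H] and Huisken–Sinestrari [HS1]. We use it in the general form due to Langford [L1]. Its localization, and the resulting gain of powers of $H$, appear in [L2, C].

For an ancient flow with $T<\infty$, the loop lemma gives no control at scales larger than $\sqrt{T-t}$. So one cannot finish by letting a radius tend to infinity. Instead we track the dependence of the constants on the integration exponent. This shows that points of almost worst pinching have *small* curvature at that scale (Proposition 4.3). In Section 5 the maximum principle then improves the pinching by a fixed amount, and we iterate.

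Classification results are used only in Section 6.

## 2. Short loops

In this section $F$ is a complete flow with $H>0$ and $|A|\le\Lambda H$, where $\Lambda\ge1$.

Since $H>0$, the map $F:M\times I\to\mathbb R^{n+1}$ is a local diffeomorphism. We give $M\times I$ the flat pulled-back metric
$$G=g_t+H^2dt^2,\qquad d\mathrm{vol}_G=H\,d\mu\,dt .$$
Paths are piecewise smooth, and their lengths are measured with $G$.

Let $\tau(x,t)=t$. Locally $\tau$ is a function on an open subset of $\mathbb R^{n+1}$, the arrival time, and $D\tau=-\nu/H$. Differentiating along a level set gives $D^2\tau(V,V)=-A(V,V)/H$ for tangent vectors $V$. Hence
$$|D^2\tau(V,V)|\le\Lambda|V|^2\qquad\text{whenever } d\tau(V)=0.\tag{2.1}$$

**Lemma 2.1.** *Let $J\subset I$ be a compact interval, $z\in M\times J$ and $L>0$. The set of points joined to $z$ by a path in $M\times J$ of length at most $L$ has compact closure.*

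*Proof.* In case (P), this set lies in $(M\times J)\cap F^{-1}(\overline{B_L(F(z))})$. In case (B), the metrics $g_t$, $t\in J$, are uniformly equivalent, because $\partial_tg=-2HA$. So the projection of the set to $M$ is bounded for a fixed complete metric. ∎

**Lemma 2.2 (loop lemma).** *Suppose that $z_1,z_2$ are joined by a path in $M\times[a,b]$ of length less than $L$, and that*
$$J:=[a-4\Lambda L^2,\ b+4\Lambda L^2]\subset I.$$
*If $F(z_1)=F(z_2)$, then $z_1=z_2$.*

*Proof.* We contract the image loop by the linear heat equation and lift the homotopy.

Translate so that $F(z_1)=0$. Reparametrize the path as a smooth map $\alpha:[0,1]\to M\times[a,b]$ that has speed at most $L$ and is constant near $0$ and near $1$. Let $c:[0,1]\times[0,\infty)\to\mathbb R^{n+1}$ solve
$$c_s=c_{\xi\xi},\qquad c(0,s)=c(1,s)=0,\qquad c(\cdot,0)=F\circ\alpha .$$
By odd reflection, $c$ is smooth up to the boundary. The derivative $c_\xi$ solves the heat equation with Neumann conditions and has mean zero. Thus $|c_\xi|\le L$, and
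$$c_\xi=\sum_{j\ge1}a_je^{-\pi^2j^2s}\cos(\pi j\xi),\qquad|a_j|\le2L .$$
Using the first bound for $s\le1$ and the series for $s\ge1$, we obtain
$$|c_\xi(\xi,s)|\le Le^{1-s}\qquad(s\ge0).\tag{2.2}$$

Since $F$ is a local diffeomorphism and $[0,1]$ is compact, there is a maximal $s_*\in(0,\infty]$ such that $c$ has a lift
$$\Gamma:[0,1]\times[0,s_*)\to M\times I,\qquad F\circ\Gamma=c,\qquad\Gamma(\cdot,0)=\alpha .$$
Lifts of constant paths are constant. Therefore $\Gamma(0,s)=z_1$ and $\Gamma(1,s)=z_2$ for all $s$.

Put $w=\tau\circ\Gamma$. In the local Euclidean coordinates given by $F$, the chain rule yields
$$w_s-w_{\xi\xi}=-D^2\tau(\Gamma_\xi,\Gamma_\xi).$$
By (2.1) and (2.2),
$$|w_s-w_{\xi\xi}|\le\Lambda L^2e^{2-2s}\qquad\text{at every point where }w_\xi=0 .$$
Hence, for $\epsilon>0$ and $s_1<s_*$, each of the two functions
$$\pm w-\Lambda L^2\int_0^se^{2-2s'}ds'-\epsilon s$$
attains its maximum over $[0,1]\times[0,s_1]$ on the parabolic boundary. There $w\in[a,b]$. Since $\int_0^\infty e^{2-2s}ds<4$, letting $\epsilon\to0$ shows that $w$ takes values in $J$.

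Each path $\Gamma(\cdot,s)$ starts at $z_1$, lies in $M\times J$, and has length at most $L$. By Lemma 2.1, the image of $\Gamma$ lies in a compact set.

Suppose $s_*<\infty$. Then $|\Gamma_s|_G=|c_s|$ is bounded, so $\Gamma(\cdot,s)$ converges uniformly, as $s\uparrow s_*$, to a lift of $c(\cdot,s_*)$. The lift then extends past $s_*$, which is a contradiction. So $s_*=\infty$.

By (2.2), the paths $\Gamma(\cdot,s)$ from $z_1$ to $z_2$ have lengths tending to zero. Hence $z_1=z_2$. ∎

Put $N=1+16\Lambda$. We say that $R>0$ is *admissible* at $z_0=(x_0,t_0)$ if
$$[t_0-NR^2,\ t_0+NR^2]\subset I.$$
For $z=(x,t)$ in the slab $M\times[t_0-R^2,t_0+R^2]$, let $d(z)$ be the infimum of the lengths of paths from $z_0$ to $z$ within that slab. Define
$$\rho=\max\Big\{\frac dR,\ \frac{|t-t_0|}{R^2}\Big\},\qquad Q_r=\{\rho<r\}\quad(0<r\le1).$$
Each $Q_r$ is an open neighbourhood of $z_0$. For $r<1$, the set $\{\rho\le r\}$ is a compact subset of $Q_1$, by Lemma 2.1. The function $d$ is locally $1$-Lipschitz for $G$ on $Q_1$. So almost everywhere on $Q_1$,
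$$|\nabla\rho|\le R^{-1},\qquad|\partial_t\rho|\le R^{-2}+R^{-1}H.\tag{2.3}$$
Here and below, $\nabla$ and $\Delta$ refer to $g_t$.

Any two points of $Q_1$ are joined within the slab by a path of length less than $2R$. By Lemma 2.2, $F$ is injective on $Q_1$. It also maps $Q_1$ into $B_R(F(z_0))$. Writing $\omega_{n+1}$ for the volume of the unit ball, we obtain the following.

**Corollary 2.3.** *If $R$ is admissible at $z_0$, then*
$$\iint_{Q_1}H\,d\mu\,dt=\mathrm{vol}_G(Q_1)\le\omega_{n+1}R^{n+1}.\tag{2.4}$$

## 3. The pinching function

Fix $K,\psi,\varepsilon$ as in Theorem 3, and put $\Lambda=\max\{1,\max_K|B|\}$.

Mollify $\psi$ with a nonnegative radial kernel on $\mathrm{Sym}$, and add a small positive multiple of $|B|^2$. This produces a smooth $O(n)$-invariant function $\tilde\psi$ with uniformly positive definite Hessian and with $|\tilde\psi-\psi|\le\varepsilon/6$ on $K$. Set
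$$\varphi=6\tilde\psi/\varepsilon-2,\qquad m_0=\max\{3,\max_K\varphi\}.$$
Then:

* the compact set $K_+=K\cap\{\varphi\ge0\}$ contains no cylindrical matrix;
* on $K$, the inequality $\varphi\le3$ implies $\psi\le\varepsilon$.

In Sections 3–5, all flows are complete and satisfy $H>0$ and $A/H\in K$. The letters $c,C$ denote positive constants depending only on $n,K,\varphi$. **They never depend on the flow, or on the parameters $p,\ell,m$ introduced below.**

Along a flow, write
$$B=\frac AH,\qquad\varphi=\varphi(B),\qquad Y=\frac{\nabla H}H,\qquad Z=\frac{|\nabla A|}H .$$
Note that $|Y|\le\sqrt n\,Z$.

**Lemma 3.1.** *There is a smooth tangent vector field $V$ with $|V|\le CZ$ such that, wherever $\varphi\ge0$,*
$$|\nabla B|^2\ge cZ^2,\tag{3.1}$$
$$cH^2\le\operatorname{div}V+CZ^2.\tag{3.2}$$

*Proof.* By the Codazzi equations, $U=\nabla A/H$ is totally symmetric. In an orthonormal frame,
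$$\nabla_kB_{ij}=U_{kij}-y_kB_{ij},\qquad y_k=\sum_iU_{kii}.$$
Fix $B\in K_+$, and regard the right side as a linear function of the totally symmetric tensor $U$. Suppose it vanishes at some $U\ne0$. Then $y\ne0$ and $y_kB_{ij}=y_iB_{kj}$, so $|y|^2B_{ij}=y_i(By)_j$. Thus $B$ has rank one and trace one, so it is cylindrical. This is impossible. The linear map is therefore injective, and compactness of $K_+$ gives (3.1).

For (3.2) we use Simons' identity in its symmetrized form (see [L1]):
$$\nabla_{(i}\nabla_{j)}A_{kl}-\nabla_{(k}\nabla_{l)}A_{ij}=S_{ijkl}:=A_{ij}(A^2)_{kl}-A_{kl}(A^2)_{ij}.$$
The tensor $S$ vanishes only if $B^2$ is a multiple of $B$, that is, only if $B$ is cylindrical. By compactness, $|S|^2\ge cH^6$ wherever $\varphi\ge0$. By the symmetries of $S$,
$$|S|^2=2S_{ijkl}\nabla_i\nabla_jA_{kl}.$$
Let $V_i=2H^{-4}S_{ijkl}\nabla_jA_{kl}$. Then $|V|\le CZ$. Since $|\nabla(H^{-4}S)|\le CH^{-2}|\nabla A|$, we get
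$$\operatorname{div}V\ge H^{-4}|S|^2-CZ^2,$$
which proves (3.2). ∎

Let $\nabla_t$ be the usual metric-compatible time derivative. The standard evolution equations are
$$(\nabla_t-\Delta)A=|A|^2A,\qquad(\partial_t-\Delta)H=|A|^2H,\qquad\partial_t\,d\mu=-H^2d\mu .$$
They give $(\nabla_t-\Delta)B=2\nabla_YB$, and hence
$$(\partial_t-\Delta)\varphi=2\langle Y,\nabla\varphi\rangle-\sum_kD^2\varphi(\nabla_kB,\nabla_kB).$$

For $\ell\in[0,m_0]$ put $f=(\varphi-\ell)_+$, so that $f\le m_0$. By (3.1) and the uniform convexity of $\varphi$, there is $\gamma=\gamma(n,K,\varphi)>0$ such that
$$(\partial_t-\Delta)f\le2\langle Y,\nabla f\rangle-\gamma fZ^2\qquad\text{on }\{f>0\}.$$

Let $p\ge3$ and $q\ge1$. The function $u=f^pH^q$ is $C^2$, and it vanishes together with its first and second derivatives on $\{f=0\}$. Put $X=\nabla f/f$ on $\{f>0\}$, and $X=0$ elsewhere. The product rule gives
$$(\partial_t-\Delta)u\le u\Big(q|A|^2-p(p-1)|X|^2-2p(q-1)\langle X,Y\rangle-q(q-1)|Y|^2-\gamma pZ^2\Big).$$
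We need two cases of this inequality. For $q=1$ it gives
$$(\partial_t-\Delta)(f^pH)\le|A|^2f^pH\qquad(p\ge3).\tag{3.3}$$

**From now on, $q=2n+2$.** We have $p(p-1)\ge p^2/2$ and
$$2p(q-1)|X||Y|\le\tfrac14p^2|X|^2+4nq^2Z^2.$$
So for $p\ge\max\{3,\,8nq^2/\gamma\}$,
$$(\partial_t-\Delta)u\le u\Big(q\Lambda^2H^2-\tfrac14p^2|X|^2-\tfrac12\gamma pZ^2\Big).\tag{3.4}$$

## 4. Local estimates

Throughout this section, $R=1$ is admissible at $z_0$. Space-time integrals and norms are taken with respect to $d\mu\,dt$. Define
$$\zeta=\min\{1,(3-4\rho)_+\},\qquad h=H\zeta,$$
both extended by zero outside $Q_1$. The function $\zeta$ is Lipschitz, has compact support in $Q_1$, and equals $1$ on $Q_{1/2}$. By (2.3),
$$|\nabla\zeta|\le4,\qquad|\partial_t\zeta|\le4(1+H).$$

**Lemma 4.1.** *There are $p_0\geq3$ and $C_1$, depending only on $n,K,\varphi$, with the following property. Let $p\ge p_0$, $\ell\in[0,m_0]$, $f=(\varphi-\ell)_+$ and $\kappa_p=C_1p^{-1/4}$. Then*
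$$\iint f^ph^{q+2}\le\kappa_p^2\iint_{\{h\le\kappa_p\}}f^ph^q.\tag{4.1}$$

*Proof.* Take $p$ large enough for (3.4). Let $u=f^pH^q$ and $\chi=\zeta^{(q+2)/2}$, and set
$$P_j=\iint f^ph^j,\qquad E=\iint u\chi^2\big(p^2|X|^2+pZ^2\big).$$
These integrals are finite, and $P_{q+2}=\iint uH^2\chi^2$. We have
$$|\nabla\chi|^2\le C\zeta^q,\qquad\chi|\partial_t\chi|\le C\zeta^{q+1}(1+H)\le C(\zeta^q+H^2\chi^2),\tag{4.2}$$
and
$$|\nabla u|\le u(p|X|+q|Y|)\le Cu\big(p^2|X|^2+pZ^2\big)^{1/2}.\tag{4.3}$$

Since $\chi$ has compact support in space-time, integrating $\frac d{dt}\int u\chi^2d\mu$ over time gives
$$0=\iint\Big(\chi^2(\partial_t-\Delta)u-2\chi\langle\nabla\chi,\nabla u\rangle+2u\chi\,\partial_t\chi-H^2u\chi^2\Big).$$
By (3.4), (4.2), (4.3) and Cauchy–Schwarz,
$$cE\le C(P_{q+2}+P_q)+CE^{1/2}P_q^{1/2}.$$
Hence
$$E\le C(P_{q+2}+P_q).\tag{4.4}$$

Next, multiply (3.2) by $u\chi^2$, which vanishes where $\varphi<0$, and integrate by parts. Using $|V|\le CZ$ and (4.3), we get
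$$P_{q+2}\le C\iint u\chi Z\Big(\chi\big(p^2|X|^2+pZ^2\big)^{1/2}+|\nabla\chi|\Big).$$
Since $\iint u\chi^2Z^2\le E/p$, Cauchy–Schwarz and (4.4) give
$$P_{q+2}\le Cp^{-1/2}E^{1/2}(E+P_q)^{1/2}\le Cp^{-1/2}(P_{q+2}+P_q).$$
For $p\ge p_0$ with $p_0$ large, we can absorb the first term on the right. For a suitable $C_1$, this gives
$$P_{q+2}\le\tfrac12\kappa_p^2P_q.$$
The set $\{h>\kappa_p\}$ contributes at most $\frac12P_{q+2}$ to the right side. Absorbing this contribution proves (4.1). ∎

Apply (4.1) with $\ell=0$ and $p=p_0$. On $\{h\le\kappa_{p_0}\}$ we have $f^{p_0}h^q\le CH$, and on $\{\varphi\ge1\}$ we have $f\geq 1$. So (2.4) gives
$$\iint_{Q_{1/2}\cap\{\varphi\ge1\}}H^{2n+4}\le C.\tag{4.5}$$

**Lemma 4.2.** *Let $f=(\varphi-1)_+$. There is $C_2=C_2(n,K,\varphi)$ such that, for every $p\ge3(q+2)$,*
$$(f^pH^{q+2})(z_0)\le C_2\iint_{Q_{1/2}}f^pH^{q+2}.$$

*Proof.* This is Moser iteration. We give the details because independence of $p$ is essential.

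Put $w=f^{p/(q+2)}H$ and $W=\Lambda^2H^2\mathbf 1_{\{\varphi\ge1\}}$. By (3.3) and (4.5),
$$(\partial_t-\Delta)w\le Ww,\qquad\|W\|_{L^{n+2}(Q_{1/2})}\le C.$$
Neither $W$ nor its bound involves $p$, and we use nothing else about the nonnegative function $w$.

For compactly supported Lipschitz functions $v$ on a time slice, the Michael–Simon inequality [MS] implies
$$\int|v|^{2+4/n}\,d\mu\le C\Big(\int v^2\,d\mu\Big)^{2/n}\int\big(|\nabla v|^2+H^2v^2\big)\,d\mu.$$
For $n=2$, apply its $L^1$ form to $v^2$. For $n\ge3$, use its $L^2$ form and Hölder's inequality. With $\sigma=1+2/n$, integration in time gives
$$\|v^2\|_{L^\sigma}\le C\Big(\sup_t\int v^2d\mu+\iint(|\nabla v|^2+H^2v^2)\Big).\tag{4.6}$$

Let $k\ge2$, let $\frac14\le r'<r\le\frac12$, and put $D=(r-r')^{-1}$. Define
$$\chi=\min\{1,D(r-\rho)_+\},\qquad v=w^{k/2}\chi.$$
Integration by parts, with $4(k-1)/k\ge2$, gives
$$\int\chi^2kw^{k-1}\Delta w\,d\mu\le-2\int|\nabla v|^2d\mu+2\int w^k|\nabla\chi|^2d\mu .$$
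By (2.3), we have $|\nabla\chi|\le D\mathbf 1_{Q_r}$ and
$$2w^k\chi|\partial_t\chi|\le\tfrac12H^2v^2+CD^2w^k\mathbf 1_{Q_r}$$
almost everywhere. Using $\partial_t\,d\mu=-H^2d\mu$, we obtain, for almost every $t$,
$$\frac d{dt}\int v^2d\mu+\int\Big(2|\nabla v|^2+\tfrac12H^2v^2\Big)d\mu\le\int\big(kWv^2+CD^2w^k\mathbf 1_{Q_r}\big)d\mu .$$
Together with (4.6), this yields
$$\|v^2\|_{L^\sigma}\le Ck\iint Wv^2+CD^2\iint_{Q_r}w^k.$$
Since $\frac1{n+2}+\frac12+\frac1{2\sigma}=1$, Hölder's inequality gives
$$\iint Wv^2\le C\|v^2\|_{L^1}^{1/2}\|v^2\|_{L^\sigma}^{1/2}.$$
By Young's inequality,
$$\|w\|_{L^{k\sigma}(Q_{r'})}\le\big(C(k^2+D^2)\big)^{1/k}\|w\|_{L^k(Q_r)}.$$

Iterate this with $k_j=(q+2)\sigma^j$ and $r_j=\frac14(1+2^{-j})$, for $j\ge0$. The $j$-th factor is at most $(C4^j)^{1/k_j}$, so the product of the factors is bounded. Therefore
$$\sup_{Q_{1/4}}w\le C\|w\|_{L^{q+2}(Q_{1/2})}.$$
Raising this to the power $q+2$ proves the lemma. ∎

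**Proposition 4.3.** *For every $\eta>0$ there are $\delta\in(0,1)$ and $\theta>0$, depending only on $\eta,n,K,\varphi$, with the following property. If $m\in[3,m_0]$,*
$$\varphi\le m\ \text{ on }Q_1\cap\{H\ge\theta\},\qquad\text{and}\qquad\varphi(z_0)\ge m-\delta,$$
*then $H(z_0)\le\eta$.*

*Proof.* Since $\kappa_p\to0$, we can fix $p\ge\max\{p_0,3(q+2)\}$ so large that
$$2C_2\,\omega_{n+1}\kappa_p^{q+1}\le\eta^{q+2}.$$
Put $\delta=1/p$, and define $\theta$ by $m_0^p\theta^{q-1}=\kappa_p^{q-1}$. Let
$$\hat f=\frac{(\varphi-1)_+}{m-1}.$$

We claim that
$$\hat f^ph^q\le\kappa_p^{q-1}H\qquad\text{on }Q_1\cap\{h\le\kappa_p\}.$$
Where $H\ge\theta$, this holds because $\hat f\le1$ and $h\le H$. Where $H<\theta$, it holds because $\hat f^ph^q\le m_0^p\theta^{q-1}H$.

Divide the inequalities of Lemma 4.2 and of Lemma 4.1 (with $\ell=1$) by $(m-1)^p$. With the claim and (2.4), they give
$$(\hat f^pH^{q+2})(z_0)\le C_2\iint\hat f^ph^{q+2}\le C_2\kappa_p^{q+1}\iint_{Q_1}H\le\tfrac12\eta^{q+2}.$$
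Since $m-1\ge2$, we have $\hat f(z_0)^p\ge(1-\frac1{2p})^p\ge\frac12$. Hence $H(z_0)\le\eta$. ∎

By parabolic scaling, Proposition 4.3 holds for every admissible radius $R$, with $H$ replaced by $RH$.

## 5. Proof of Theorem 3

We use the standard maximum principle for bounded subsolutions, and recall its proof.

**Lemma 5.1.** *On a complete flow, let $v$ be a bounded $C^2$ function on $M\times[a,b]$, where $[a,b]\subset I$. If $(\partial_t-\Delta)v\le0$, then $v\le\sup v(\cdot,a)$.*

*Proof.* In case (P), use $(\partial_t-\Delta)|F|^2=-2n$. For $\epsilon>0$, the function
$$v-\epsilon\big(|F|^2+(2n+1)(t-a)\big)$$
is a strict subsolution. It attains its maximum by properness, and must do so at $t=a$. Let $\epsilon\to0$.

In case (B), let $y=(v-\sup v(\cdot,a))_+$, and let $r$ be the $g_a$-distance from a fixed point. For compactly supported Lipschitz functions $\chi$ on $M$,
$$\frac d{dt}\int y^2\chi^2d\mu\le2\int y^2|\nabla\chi|^2d\mu.$$
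The metrics $g_t$ are uniformly equivalent, and their volume growth is at most exponential by Bishop–Gromov. So for large $L$ we may integrate in time, take $\chi=(e^{-Lr}-\epsilon)_+$, and let $\epsilon\to0$. The function $\Phi(t)=\int y^2e^{-2Lr}d\mu$ is then bounded and satisfies $\Phi(t)\le L'\int_a^t\Phi$ for some constant $L'$. Gronwall's inequality gives $y=0$. ∎

For $m\in\mathbb R$, consider the following statement.

> $(\mathrm S_m)$ There is $\Theta_m>0$ such that every flow as in Theorem 3 satisfies $\varphi\le m$ wherever $tH^2\ge\Theta_m$.

Statement $(\mathrm S_{m_0})$ is trivial, and $(\mathrm S_3)$ implies Theorem 3. Fix
$$\eta=(8N\Lambda^2)^{-1/2},$$
and let $\delta,\theta$ be given by Proposition 4.3. We will prove
$$(\mathrm S_m)\ \Longrightarrow\ (\mathrm S_{m-\delta/4})\qquad\text{for every }m\in[3,m_0].\tag{5.1}$$
Since $\delta$ does not depend on $m$, finitely many applications of (5.1) give $(\mathrm S_3)$.

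Assume $(\mathrm S_m)$. Take a flow as in Theorem 3 and a time in $(0,T)$. After parabolic rescaling, that time is $1$, so $(0,1]\subset I$. Below, $C'$ denotes constants depending only on $n,K,\varphi$ and $\Theta_m$.

**Step 1: a type I bound with a small constant.** Let $z_0=(x_0,t_0)$ with $\frac12\le t_0<1$ and $\varphi(z_0)\ge m-\delta$. Define
$$R^2=\min\Big\{\frac{1-t_0}{2N},\ \frac{\theta^2}{4\Theta_m}\Big\}.$$
Then $[t_0-NR^2,t_0+NR^2]\subset[\frac14,1]$, so $R$ is admissible at $z_0$.

At any point of $Q_1$ where $RH\ge\theta$, we have $tH^2\ge\theta^2/(4R^2)\ge\Theta_m$, and hence $\varphi\le m$. Proposition 4.3 therefore gives $H(z_0)\le\eta/R$. By the choice of $\eta$,
$$|A|^2\le\Lambda^2H^2\le\frac1{4(1-t)}+C'\qquad\text{on }\{\varphi\ge m-\delta\},\quad\tfrac12\le t<1.\tag{5.2}$$

**Step 2: an integrable bound.** Let $v_1=(\varphi-m+\delta)_+^3H$. By (5.2), $v_1$ is bounded on $M\times[\frac12,b]$ for each $b<1$, and $v_1(\cdot,\frac12)\le C'$. By (3.3) and (5.2),
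$$(\partial_t-\Delta)v_1\le\Big(\frac1{4(1-t)}+C'\Big)v_1\qquad\text{on }M\times[\tfrac12,1).$$
Lemma 5.1, applied to $e^{-C't}(1-t)^{1/4}v_1$, gives $v_1\le C'(1-t)^{-1/4}$. Consequently,
$$|A|^2\le C'(1-t)^{-1/2}\qquad\text{on }\{\varphi\ge m-\delta/2\},\quad\tfrac12\le t<1.\tag{5.3}$$

**Step 3: a uniform bound.** Let $v_2=(\varphi-m+\delta/2)_+^3H$, so that $0\le v_2\le v_1$. By (3.3) and (5.3),
$$(\partial_t-\Delta)v_2\le C'(1-t)^{-1/2}v_2 .$$
Lemma 5.1, applied to $e^{2C'\sqrt{1-t}}v_2$, gives $v_2\le C'$ on $M\times[\frac12,1)$. By continuity, the same bound holds at $t=1$.

Hence $H\le C'$ at time $1$ wherever $\varphi\ge m-\delta/4$. The flow and the time were arbitrary, and $tH^2$ is scale invariant. This proves $(\mathrm S_{m-\delta/4})$, and with it (5.1) and Theorem 3. ∎

## 6. Ancient solutions

**Proof of Theorem 2.** Apply (1.1) to the restriction of the flow to $(a,T)$. At any point $(x,t)$ with $t>a$,
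$$\lambda_1\ge-\varepsilon H-C(n,\Lambda,\varepsilon)(t-a)^{-1/2}.$$
Let $a\to-\infty$, and then let $\varepsilon\to0$. ∎

The remaining proofs use the following known results. A flow is called *convex* if its time slices are boundaries of convex open sets.

* **(K1)** (Sacksteder [S].) A smooth, complete, connected immersed hypersurface of $\mathbb R^{n+1}$, $n\ge2$, whose sectional curvatures are nonnegative and not all zero, is embedded as the boundary of a convex open set.
* **(K2)** ([BLL, Theorems 1.1–1.3].) Suppose a convex ancient flow with $H>0$ is uniformly $(n-1)$-convex, or is not contained in a slab. Then it is noncollapsed: its inscribed radius is at least $1/H$ everywhere.
* **(K3)** ([BLL, Corollary 1.7], based on [ADS, BC].) For $n\ge3$, the only convex, uniformly two-convex ancient flows are the four models listed in Theorem 1.
* **(K4)** ([Wa, HK] and [BL, Theorem 1.2].) The tangent flow at $-\infty$ of a convex, noncollapsed ancient flow with $H>0$ is a multiplicity-one round sphere or cylinder. Every ancient flow with such a tangent flow is one of the models listed in Corollary 4.

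**Proof of Theorem 1 and Corollary 4.** In every case the flow is pinched, so $A\ge0$ by Theorem 2. Each time slice is complete, and it has nonnegative sectional curvature by the Gauss equation.

No time slice is flat. Under the hypotheses of Theorem 1 or Corollary 4(a), the flow is uniformly $(n-1)$-convex, so $\lambda_{n-1}\lambda_n>0$ everywhere. Under those of Corollary 4(b), each slice is compact, so it has a point where all principal curvatures are positive.

By (K1), the flow is embedded and convex. Theorem 1 now follows from (K3), and Corollary 4 follows from (K2) and (K4).

For the last assertion of Corollary 4, note that a surface with $H>0$ is uniformly two-convex. So in case (b) with $n=2$, the flow is closed, noncollapsed and uniformly two-convex, and the theorem of [ADS] applies. ∎
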